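# Analytic periodic and quasi-periodic Euler flows with isochronous layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real-analytic solutions of the two dimensional incompressible Euler equation that are periodic or quasi-periodic in time and are not rigid motions of a fixed pattern. For an open and dense set of analytic functions $f$ and every small $\kappa>0$, the convex domain $\{r<1+\kappa f\}$ carries a non-stationary analytic flow in which all particles return to their starting points at the same time. On the round sphere, every resonant triad of Rossby–Haurwitz waves gives rise to non-rigid analytic traveling waves with two frequencies. The proof straightens all the level curves of the vorticity at once, with a common rational rotation number. No small divisors remain, and the problem reduces to a finite dimensional variational one. To our knowledge, these are the first analytic non-rigid recurrent Euler flows in a fixed bounded planar domain or on the sphere.

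## 1 Introduction

This work concerns recurrent motions of a two dimensional ideal fluid, which are expected to organize its long time dynamics [DE23]. In the examples known to us, the vorticity is either carried by a rigid motion or constant on some open set. We construct solutions of neither kind. This introduction presents the equation and the results, places them in the literature, and describes the steps of the proof.

### 1.1 Isochronous solutions of the Euler equation and main results

Let $\Sigma$ be either the unit sphere $\mathbb S^2\subset\mathbb R^3$ or the closure of a bounded simply connected planar domain with analytic boundary. Set $\nabla^\perp\psi\triangleq x\times\nabla\psi$ on the sphere and $\nabla^\perp\psi\triangleq(-\partial_2\psi,\partial_1\psi)$ in the plane, and let $\{\psi,\zeta\}\triangleq\nabla^\perp\psi\cdot\nabla\zeta$. A function is *normalized* if it has zero mean (sphere) or vanishes on the boundary (plane). The Euler equation reads
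$$\partial_t\zeta+\{\psi,\zeta\}=0,\qquad \Delta\psi=\zeta,\qquad \psi\text{ normalized}.\tag{1.1}$$
The letter $\lambda$ denotes the longitude or the polar angle, and $R_\alpha$ is the rotation $\lambda\mapsto\lambda+\alpha$.

**Definition 1.1 (Rigid and isochronous solutions).** A solution of (1.1) is *rigid* if for every $t$ there is an orientation preserving isometry $\mathcal R$ of $\Sigma$ with $\zeta(t)=\zeta(0)\circ\mathcal R$. It is *isochronous* if its flow map at some time $T>0$ is the identity.

An isochronous solution is $T$-periodic. Its flow is a closed geodesic of the group of area preserving diffeomorphisms, in the sense of Arnold [A66].

The question we address is whether (1.1) has a real-analytic periodic or quasi-periodic solution that is not rigid. The difficulty is shear. Neighboring level curves of the vorticity usually turn at different speeds, so a time dependent flow resonates with a dense set of them. An analytic vorticity cannot be flattened near these resonances.

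**Main results.** For $R>1$, let $\mathcal H_R$ be the real Banach space of functions
$$f(\lambda)=\sum_{k\geqslant1}\operatorname{Re}\big(f_ke^{ik\lambda}\big),\qquad \|f\|\triangleq\sum_{k\geqslant 1}|f_k|R^k<\infty .$$

**Theorem 1.1 (Analytic periodic flows in generic nearly circular domains).** *Let $R>1$. There is an open and dense set $\mathcal O\subset\mathcal H_R$, containing $\cos3\lambda$, with the following property. For $f\in\mathcal O$ and every $0<\kappa<\kappa_0(f)$, the equation (1.1) in*
$$\Omega_\kappa\triangleq\{re^{i\lambda}\ :\ 0\leqslant r<1+\kappa f(\lambda)\}$$
*has a solution $\zeta$ such that:*

1. *$\zeta$ is real-analytic on $\mathbb R\times\overline{\Omega}_\kappa$;*
2. *$\zeta$ is isochronous with $T=2\pi q$, where $q$ is an integer of order $\kappa^{-2}$;*
3. *$\zeta$ is not stationary and not rigid;*
4. *$\zeta=2+O(\kappa^2)$, and $\zeta(t)$ has exactly one critical point for every $t$.*

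On the sphere, $\zeta=2x_3$ is the rotation with unit angular velocity. Its linear oscillations are the Rossby–Haurwitz waves [H40], with profiles $\mathbf e_{n,m}\triangleq P_n^m(x_3)e^{im\lambda}$ and frequencies $m\big(1-\frac2{n(n+1)}\big)$.

**Definition 1.2 (Resonant triad).** Three pairs of integers $(n_i,m_i)$ with $1\leqslant m_i\leqslant n_i$ and $n_1\neq n_2$ form a *resonant triad* if, with $\Lambda_i\triangleq n_i(n_i+1)$,
$$m_1+m_2=m_3,\qquad \frac{m_1}{\Lambda_1}+\frac{m_2}{\Lambda_2}=\frac{m_3}{\Lambda_3},\qquad \int_{\mathbb S^2}\mathbf e_{n_1,m_1}\{\mathbf e_{n_2,m_2},\overline{\mathbf e}_{n_3,m_3}\}\neq0 .$$

**Theorem 1.2 (Analytic traveling quasi-periodic flows on the sphere).** *Fix a resonant triad and set*
$$\omega_i\triangleq m_i\Big(1-\frac{2(1+\varepsilon)}{\Lambda_i}\Big).$$
*For every small $\varepsilon\neq0$, the equation (1.1) on $\mathbb S^2$ has a real-analytic, non-rigid solution*
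$$\zeta=2x_3+\varepsilon\,\check\zeta_\varepsilon(m_1\lambda-\omega_1t,\ m_2\lambda-\omega_2t,\ x_3),\tag{1.2}$$
*where $\check\zeta_\varepsilon$ is $2\pi$-periodic in its first two arguments. Every $C^k$ norm of $\zeta-2x_3$ is $O(\varepsilon)$. If $\varepsilon$ is rational, $\zeta$ is isochronous. If $\varepsilon$ is irrational, the orbit of $\zeta$ is dense in a two dimensional torus.*

*The pairs $(6,3),(14,6),(9,9)$ form a resonant triad. For this triad,*
$$\zeta=2x_3+\varepsilon\sum_{i=1}^3A_iP_{n_i}^{m_i}(x_3)\cos(m_i\lambda-\omega_it+\phi_i)+o(\varepsilon).\tag{1.3}$$
*The amplitudes $A_i>0$ do not depend on $\varepsilon$ and give the three waves equal kinetic energies. The phases $\phi_i$ may depend on $\varepsilon$.*

Some remarks are in order.

1. No symmetry of the domain is assumed in Theorem 1.1. No value of the small parameters $\kappa$ and $\varepsilon$ is removed, so there are no Cantor sets.
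2. The isochronous solutions in both theorems are analytic closed geodesics whose velocity field is not steady in any rotating frame.
3. A change of frame turns Theorem 1.2 into a statement about the Euler equation with Coriolis force on a sphere rotating at any rate.
4. The method gives one frequency in a planar domain and two on the sphere. We make no claim about more frequencies, or about domains far from a disc.

### 1.2 Literature discussion

**Rigid motions.** Rotating vortex patches bifurcate from the disc [B82], and smooth rotating vortices were constructed in [CCG19]. On the sphere, a Rossby–Haurwitz wave of a single degree is an exact analytic solution, and further steady and traveling waves were found in [CG22]. All of these are rigid. Resonant triads of Rossby–Haurwitz waves have been studied through truncated amplitude equations; see [KL07] for a list. Theorem 1.2 produces exact solutions from them.

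**Non-rigid motions.** KAM and Nash–Moser methods give quasi-periodic vortex patches [BHM23], leapfrogging patches [HHM25], periodic patches in bounded domains [HHR24], and periodic patches near dipoles [FHM26]. In these works the vorticity is piecewise constant. Smooth periodic and quasi-periodic solutions are obtained by gluing localized flows [CF13, EPT23, EFR25]. Their vorticity vanishes on open sets, so they cannot be analytic. The quasi-periodic waves of [BFMT25] require an external force. The explicit Ptolemaic flows [AY84] are analytic, but they are posed on a region that moves with the fluid. Some steady members of that family are isochronous flows in hypotrochoids. For the generic effect of shear, see [DEJ24].

**Geodesics of diffeomorphism groups.** Conjugate points along the rotation of the sphere were found by Misiołek [M93]. The exponential map is Fredholm in two dimensions [EMP06] and is not injective near conjugate points [M15]. Steady isochronous flows are studied in [DMSY22]. The compactness used below is the mechanism behind the Fredholm theorem of [EMP06], although we do not use that theorem itself.

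### 1.3 Ideas of the proof

**Straightening the layers.** We start from the approach of Franzoi and Roulley [FR26] to quasi-periodic electron layers in the Vlasov–Poisson equation. They describe a transported density through the curves that bound it. They straighten the transport along these curves by symplectic diffeomorphisms, which leaves a perturbation of order $-1$. They also restrict to traveling waves, so that a momentum condition discards resonances, and tune the frequencies with a geometric parameter.

An analytic vorticity has a continuum of layers. A Diophantine condition cannot hold on all of them if their rotation number varies. We therefore require all the layers to have the same rotation number, and we leave the value of the vorticity on each layer as an unknown. This freedom also allows the rotation number to be rational. The term of order $-1$ is then compact, and no KAM iteration is needed.

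**A formulation without loss of derivatives.** The unknown is a loop of area preserving maps. The equation says that its Cauchy invariant does not depend on time. It contains only first derivatives of the map and of its velocity, as in [ZF14]. We solve it with the implicit function theorem in an algebra of analytic functions.

**The reduced problem.** On the kernel of the linearized operator, the equation is the gradient of a reduced action, as in the theorems of Weinstein [W73] and Moser [Mo76]. On the sphere the momentum condition selects the kernel, and a triad makes the cubic part of the action nonzero. In a nearly circular domain the slow dynamics is a small perturbation of a Rossby wave problem in the disc. The geometric parameter $\kappa$ places us just past its first bifurcation, where the reduced action has a stable local extremum.

## 2 Variational structure and its linearization

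Let $M\triangleq\mathbb S^2$ if $\Sigma=\mathbb S^2$, and let $M\triangleq\overline{\mathbb D}\subset\mathbb C$ otherwise. Set $h\triangleq-x_3$ on the sphere and $h\triangleq|x|^2/2$ on the disc, so that $\{h,\cdot\}=\partial_\lambda$. We write $\mathbb T\triangleq\mathbb R/2\pi\mathbb Z$, and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\mathbb T\times M)$.

### 2.1 Loops and their action

A *loop* is a smooth map $X:\mathbb T\times M\to\Sigma$ such that every $X(\tau,\cdot)$ is a diffeomorphism with constant Jacobian $c=|\Sigma|/|M|$. It has a unique normalized stream function $\psi$, defined by $\partial_\tau X=(\nabla^\perp\psi)\circ X$. For a smooth function $V$ on $\Sigma$, define
$$\mathcal C_V(X)\triangleq c\,(\Delta\psi+V)\circ X,\qquad \mathcal S_V(X)\triangleq\int_{\mathbb T}\int_\Sigma\Big(\tfrac12|\nabla\psi|^2-V\psi\Big).$$
The pull-back of the velocity one-form is $\sum_i\partial_\tau X_i\,dX_i$. Its exterior derivative gives Cauchy's formula
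$$\mathcal C_0(X)=\sum_i\{\partial_\tau X_i,X_i\}.\tag{2.1}$$

**Proposition 2.1.** *(i) We have*
$$\partial_\tau\mathcal C_V(X)=c\,\big(\partial_\tau\Delta\psi+\{\psi,\Delta\psi+V\}\big)\circ X.$$
*In particular, $\Delta\psi$ solves (1.1) if and only if $\mathcal C_0(X)$ does not depend on $\tau$.*

*(ii) Let $X_\sigma$ be a smooth family of loops, and write $\partial_\sigma X=dX\,\nabla^\perp\xi$ with $\xi$ normalized. Then*
$$\partial_\sigma\mathcal S_V(X)=-c\,\langle\partial_\tau\xi,\mathcal C_V(X)\rangle .$$

*Proof.* Item (i) is the chain rule. For (ii), the function $\xi$ exists because $(dX)^{-1}\partial_\sigma X$ is divergence free and tangent to the boundary. Set $\tilde\xi\triangleq c\,\xi\circ X^{-1}$. For every test function $u$,
$$\partial_\tau(u\circ X)=\{\psi,u\}\circ X,\qquad\partial_\sigma(u\circ X)=\{\tilde\xi,u\}\circ X .$$
Equality of the mixed derivatives and the Jacobi identity give
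$$\partial_\sigma\psi=\partial_\tau\tilde\xi+\{\psi,\tilde\xi\}=c\,(\partial_\tau\xi)\circ X^{-1}.$$
There is no additive constant, since both sides are normalized. Insert this in $\partial_\sigma\mathcal S_V=-\iint(\Delta\psi+V)\partial_\sigma\psi$ and change variables. ∎

### 2.2 Linear dynamics

The *model problem* is the equation $\partial_\tau\mathcal C_V(X)=0$ with $\Sigma=M$ and $V=\beta\varrho$, where $\beta\in\mathbb R$. On the sphere, $\varrho\triangleq h$. On the disc, $\varrho$ is an analytic function of $h$ with $\varrho'\triangleq d\varrho/dh>0$. In this case
$$\partial_\tau\mathcal C_{\beta\varrho}(X)=\big(\mathcal L_\beta\psi+\{\psi,\Delta\psi\}\big)\circ X,\qquad\mathcal L_\beta\triangleq\Delta\partial_\tau-\beta\varrho'\partial_\lambda .\tag{2.2}$$
The operator $\mathcal L_\beta$ is skew-symmetric on normalized functions.

Let $\Lambda_{m,k}$ be the $k$-th eigenvalue of $-\Delta\phi=\Lambda\varrho'\phi$ on normalized functions with angular dependence $e^{im\lambda}$. These eigenvalues are positive and simple. On the disc they increase strictly with $|m|$, by the min-max principle. On the sphere they are the numbers $n(n+1)$ with $n\geqslant\max(|m|,1)$.

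A *mode* is a function $\phi e^{ij\tau}$, where $\phi$ is such an eigenfunction and $j\in\mathbb Z\setminus\{0\}$. It is annihilated by $\mathcal L_\beta$ exactly when
$$j\Lambda_{m,k}+\beta m=0.\tag{2.3}$$
We call such a mode *resonant*. We need two explicit cases.

**Lemma 2.1.** *On the disc, let $\varrho'$ be constant and $\beta=\Lambda_{2,1}/2$. Then the only resonant modes have $k=1$ and $(m,j)=\pm(2,-1)$.*

*Proof.* We have $\varrho'\Lambda_{m,1}=\mathtt j_m^2$, where $\mathtt j_m$ is the first positive zero of the Bessel function $J_m$. It is enough to show that $\mathtt j_m^2/m>\mathtt j_2^2/2$ for all $m\geqslant1$ with $m\neq2$.

For $m=1,\dots,5$, the values of $\mathtt j_m^2/m$ are $14.68,\ 13.19,\ 13.57,\ 14.40,\ 15.39$ to two decimals [AS, Table 9.5]. For $m\geqslant5$, the Rayleigh quotient and the bound $r^{-2}\geqslant1$ give
$$\mathtt j_m^2\geqslant\mathtt j_5^2+m^2-25>m^2+51>14m.\qquad∎$$

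**Lemma 2.2.** *The pairs $(6,3),(14,6),(9,9)$ form a resonant triad. On the sphere, for $\beta=-70$, the resonant modes with $m>0$ and $(m,j)\in\mathbb Z(3,5)+\mathbb Z(6,2)$ are*
$$(n,m,j)=(6,3,5),\quad(14,6,2),\quad(9,9,7),\quad(6,6,10),\quad(14,12,4).$$

*Proof.* We have $\frac3{42}+\frac6{210}=\frac9{90}$. Let $w\triangleq x_1+ix_2$. Then $\mathbf e_{n,m}$ is a nonzero multiple of $w^mP_n^{(m)}(x_3)$, where $P_n^{(m)}$ is the $m$-th derivative of the Legendre polynomial. The lowering operator $\{\bar w,\cdot\}$ maps $\mathbf e_{6,3}$ to a nonzero multiple of $\mathbf e_{6,2}$.

After an integration by parts, the integral in Definition 1.2 is therefore a nonzero multiple of
$$\int_{\mathbb S^2}\bar w^8\,\mathbf e_{6,2}\,\mathbf e_{14,6},\qquad\text{hence of}\qquad\int_{-1}^1\big[(1-x^2)^2P_6''(x)\big]P_{14}^{(6)}(x)\,(1-x^2)^6\,dx.$$
Here $P_{14}^{(6)}$ is the orthogonal polynomial of degree $8$ for the weight $(1-x^2)^6$. The bracket has degree exactly $8$, so the integral is not zero.

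The lattice consists of the pairs $(3\mu,j)$ with $j\equiv5\mu\pmod 8$, and (2.3) reads $j\,n(n+1)=210\mu$. Since $3\mu\leqslant n$, we need $\gcd(n(n+1),210)\geqslant3(n+1)$. This leaves the following values of $n$. In each case $(\mu,j)=l(\mu_0,j_0)$ with $1\leqslant l\leqslant l_{\max}$.

| $n$ | 5 | 6 | 9 | 14 | 20 | 35 | 69 |
|---|---|---|---|---|---|---|---|
| $(\mu_0,j_0)$ | (1,7) | (1,5) | (3,7) | (1,1) | (2,1) | (6,1) | (23,1) |
| $l_{\max}$ | 1 | 2 | 1 | 4 | 3 | 1 | 1 |

The congruence holds only for $n=6$ with $l=1,2$, for $n=9$, and for $n=14$ with $l=2,4$. ∎

## 3 Reformulation with loops near the identity

### 3.1 The functional

Fix $\mathtt r\triangleq R^{1/3}$; on the sphere any $\mathtt r>1$ will do. We use the spaces $\mathcal A^k$ and $\mathcal B^k$ of Appendix A. Their elements are analytic on $M$ and have absolutely summable Fourier series in $\tau$. Elements of $\mathcal B^k$ have one more derivative in $\tau$.

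Let $\Pi$ be the operator that subtracts the mean in $\tau$. Define the real spaces
$$\mathcal X\triangleq\{\chi\in\mathcal B^4:\ \Pi\chi=\chi,\ \chi\text{ normalized}\},\qquad\mathcal Y\triangleq\{u\in\mathcal A^2:\ \Pi u=u\}.$$
On the sphere, elements of $\mathcal Y$ are also required to have zero mean on $M$.

On the disc, a *datum* is a triple $\mathfrak d=(D,g,V)$, where $D$ and $V$ are real valued and $g$ is a real $2\times2$ matrix. Each entry is a series
$$\sum c_{klj}\,b^k\bar b^{\,l}e^{ij\tau},\qquad b\in\mathbb C,\qquad\text{with norm}\quad\sum|c_{klj}|\,\mathtt r^{2(k+l)}.$$
For $D$ the norm has an extra factor $1+|j|$. The *model data* are $\mathfrak d_\beta\triangleq(1,I,\beta\varrho)$. On the sphere we use only model data, with $I$ the $3\times3$ identity matrix.

**Lemma 3.1 (Chart).** *For $\chi\in\mathcal X$ near $0$ and $D$ near $1$, there is a map $Y=Y(\chi,D)\in\mathcal B^3$, depending analytically on $(\chi,D)$, such that:*

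- *each $Y(\tau,\cdot)$ is a diffeomorphism of $M$, and $D(\tau,Y)\operatorname{Jac}Y$ is constant on $M$;*
- *$Y(\chi,1)=\mathrm{id}+\nabla^\perp\chi+O(\|\chi\|^2)$.*

*The construction commutes with time translations. If $D=1$, it also commutes with the rotations $R_\alpha$.*

*Proof.* On the disc, put $Y=\mathrm{id}+\eta$ and write
$$D(\tau,Y)\operatorname{Jac}Y=1+\operatorname{div}\eta+\mathcal Q(\eta,D).$$
By Lemma A.1, $\mathcal Q$ is analytic with values in $\mathcal B^2$, and $\mathcal Q(\eta,1)=O(\|\eta\|^2)$. Let $\mathcal N(u,v)\triangleq\nabla\alpha$, where $\Delta\alpha-u$ is constant and $\partial_r\alpha=v$ on the circle. This operator is bounded from $\mathcal B^2\times\mathcal B^3$ to $\mathcal B^3$. The implicit function theorem solves
$$\eta=\nabla^\perp\chi-\mathcal N\big(\mathcal Q(\eta,D),\tfrac12|\eta|^2\big).$$
Then $\operatorname{div}\eta+\mathcal Q$ is constant on $M$. On the circle, $x\cdot\eta=-|\eta|^2/2$, which means $|Y|=1$. Since $Y$ is $C^1$-close to the identity, it is a diffeomorphism.

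On the sphere, put $Y=(x+\eta)(1+|\eta|^2)^{-1/2}$ with $\eta$ tangent. Then
$$\operatorname{Jac}Y=\tfrac12\sum\epsilon_{ikl}Y_i\{Y_k,Y_l\}=1+\operatorname{div}\eta+\mathcal Q(\eta),$$
with $\mathcal Q$ analytic and $\mathcal Q(\eta)=O(\|\eta\|^2)$. We solve $\eta=\nabla^\perp\chi-\nabla\Delta^{-1}\mathcal Q(\eta)$, where $\Delta^{-1}$ annihilates constants. In both cases the symmetries follow from uniqueness. ∎

With $Y=Y(\chi,D)$, define
$$\Gamma(\chi,\mathfrak d)\triangleq\sum_{k,l}\{g_{kl}(\tau,Y)\,\partial_\tau Y_k,\,Y_l\}+V(\tau,Y)\operatorname{Jac}Y,\qquad\mathcal G\triangleq\Pi\Gamma.\tag{3.1}$$
By Lemma A.1, $\mathcal G$ is an analytic map into $\mathcal Y$. No time derivative falls on $g$ or $V$. For model data, $\Gamma=\mathcal C_{\beta\varrho}(Y)$ by (2.1), and
$$\mathcal G(0,\mathfrak d_\beta)=0,\qquad d_\chi\mathcal G(0,\mathfrak d_\beta)=\mathcal L_\beta.\tag{3.2}$$
We do not impose the time average of $\Gamma$. It determines the vorticity carried by each particle.

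### 3.2 Nearly circular domains as perturbations of the model

For $f\in\mathcal H_R$, set
$$\varrho_f(b)\triangleq2\sum_{k\geqslant2}k(k-1)^2|f_k|^2|b|^{2k-4}.\tag{3.3}$$
If $f_3\neq0$, then $\varrho_f'>0$. For $f=\cos3\lambda$ we have $\varrho_f=48h$.

**Lemma 3.2.** *For small $\kappa>0$ there is an analytic diffeomorphism $F:\overline{\mathbb D}\to\overline\Omega_\kappa$, and for each integer $q\geqslant1$ there is a datum $\mathfrak d_{\kappa,q}=(D,g,V)$, with the following properties.*

*(i) We have $\|\mathfrak d_{\kappa,q}-(1,I,q\kappa^2\varrho_f)\|\leqslant C_f(\kappa+q\kappa^3)$. The time translates of $\mathfrak d_{\kappa,q}$ depend analytically on the shift.*

*(ii) If $Y=Y(\chi,D)$ is smooth, then $X\triangleq F(e^{iq\tau}Y)$ is a loop in $\overline\Omega_\kappa$, and*
$$\mathcal C_0(X)=2qc+\Gamma(\chi,\mathfrak d_{\kappa,q}).$$

*Proof.* ▶ **Choice of $F$.** Let $p(b)\triangleq\sum f_kb^{k-1}$, so that $f=\operatorname{Re}(bp)$ on the circle. The map $F^0(b)\triangleq b\,(1+\kappa\operatorname{Re}(bp))$ sends $\overline{\mathbb D}$ diffeomorphically onto $\overline\Omega_\kappa$. The vector field $u_1\triangleq\bar p-b\operatorname{Re}(bp)$ is tangent to the circle.

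Let $u_2$ be another field tangent to the circle, to be chosen, and let $\Phi^u$ denote the time one flow of $u$. Define
$$F\triangleq F^0\circ\Phi^{\kappa u_1}\circ\Phi^{\kappa^2u_2}=b+\kappa\bar p+\kappa^2v+O(\kappa^3).$$
Here $v-u_2$ does not depend on $u_2$. Set
$$\mathsf J\triangleq\operatorname{Jac}F,\qquad \mathsf W\triangleq\sum_i\{\partial_\lambda F_i,F_i\}.$$
In complex notation, $\mathsf W\,dA=\operatorname{Re}\big(d\,\overline{\partial_\lambda F}\wedge dF\big)$.

For the map $b+\kappa\bar p$, these two functions are exactly
$$1-\kappa^2|p'|^2\qquad\text{and}\qquad 2+2\kappa^2\operatorname{Re}\big((bp')'\,\overline{p'}\big).$$
Their linearizations at the identity in the direction $v$ are $\operatorname{div}v$ and $\partial_\lambda\operatorname{curl}v+2\operatorname{div}v$. Hence
$$\mathsf J=1+\kappa^2\big(\operatorname{div}v-|p'|^2\big)+O(\kappa^3),$$
$$\mathsf W-2\mathsf J=\kappa^2\Big(2\operatorname{Re}\big((2p'+bp'')\overline{p'}\big)+\partial_\lambda\operatorname{curl}v\Big)+O(\kappa^3).$$

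A field tangent to the circle can have any prescribed divergence and curl with zero angular mean: solve one Neumann problem and one Dirichlet problem. So we can choose $u_2$ to cancel the non-radial parts of both coefficients of $\kappa^2$. The angular mean of the second coefficient is $\varrho_f$. Thus
$$\mathsf J=1+\kappa^2\mathsf J_2(|b|^2)+O(\kappa^3),\qquad\mathsf W-2\mathsf J=\kappa^2\varrho_f+O(\kappa^3).\tag{3.4}$$

We now check in which norm this holds. Regard $b$ and $\bar b$ as independent complex variables. For a source $b^k\bar b^{\,l}$ with $k\neq l$, both boundary value problems are solved by
$$\frac{b^{k+1}\bar b^{\,l+1}}{4(k+1)(l+1)}$$
plus a harmonic monomial of degree $|k-l|$ with bounded coefficient. All the fields above are therefore holomorphic on the polydisc of radius $R$. Consequently (3.4) and $dF=I+O(\kappa)$ hold uniformly on a polydisc of radius larger than $\mathtt r^2$.

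▶ **The datum.** Let $F_\tau(b)\triangleq F(e^{iq\tau}b)$ and
$$D\triangleq\mathsf J(e^{iq\tau}b),\qquad g\triangleq dF_\tau^\top dF_\tau,\qquad V\triangleq q\,(\mathsf W-2\mathsf J)(e^{iq\tau}b).$$
The radial terms in (3.4) do not depend on $\tau$, so $\partial_\tau D=O(q\kappa^3)$. This gives the estimate in (i). Analyticity under time translations follows from holomorphy on the larger polydisc.

For (ii), $\operatorname{Jac}X=D(\tau,Y)\operatorname{Jac}Y$ is constant on $M$, so it equals $c=|\Omega_\kappa|/\pi$. Moreover,
$$\partial_\tau X=q\,(\partial_\lambda F)(e^{iq\tau}Y)+dF_\tau(Y)\,\partial_\tau Y.$$
In (2.1), the second term gives the first sum in (3.1). The first term gives
$$q\,\mathsf W(e^{iq\tau}Y)\operatorname{Jac}Y=2qc+V(\tau,Y)\operatorname{Jac}Y.\qquad∎$$

The matrix $g$ oscillates rapidly in $\tau$ when $q$ is large. This is harmless, because $g-I$ is small in a norm with no weight on the time frequencies.

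## 4 Reduction to the kernel

Fix $\beta_*\neq0$. The torus $\mathbb T^2$ acts by translations of $(\tau,\lambda)$. Let $\mathbb G$ be a closed subgroup. If $\mathbb G$ is not trivial, we consider only model data and restrict $\mathcal X$ and $\mathcal Y$ to $\mathbb G$-invariant functions.

Let $K$ be the space of real $\mathbb G$-invariant linear combinations of resonant modes for $\beta_*$. For $z\in K$, define
$$\mathsf Q(z)\triangleq\langle\varrho'\partial_\lambda z,\partial_\tau z\rangle=-\frac1{\beta_*}\|\nabla\partial_\tau z\|_{L^2}^2,\qquad \mathsf H(z)\triangleq-\big\langle z,\{\partial_\tau z,\Delta\partial_\tau z\}\big\rangle.\tag{4.1}$$
The two expressions for $\mathsf Q$ agree because $\mathcal L_{\beta_*}z=0$. In particular $\mathsf Q$ is definite. We give $K$ the $L^2$ norm, denoted $|z|$.

**Proposition 4.1 (Reduced action).** *The space $K$ is finite dimensional and contained in $\mathcal X$. For $z$ in a ball $B\subset K$ around $0$ and $\mathfrak d$ near $\mathfrak d_{\beta_*}$, there are an element $\chi(z,\mathfrak d)\in\mathcal X$ and a one-form $\vartheta_{\mathfrak d}$ on $B$, analytic in $(z,\mathfrak d)$, such that:*

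*(i) If $\vartheta_{\mathfrak d}(z)=0$, then $\mathcal G(\chi(z,\mathfrak d),\mathfrak d)=0$.*

*(ii) Suppose $\mathfrak d$ is a model datum or one of the $\mathfrak d_{\kappa,q}$. Then the map $Y$ associated with $\chi(z,\mathfrak d)$ is real-analytic in $(z,\tau,x)$, and $\vartheta_{\mathfrak d}=ds_{\mathfrak d}$ for a function with $s_{\mathfrak d}(0)=0$.*

*(iii) For $\mathfrak d=\mathfrak d_{\beta_*+\delta}$, we have $s_{\mathfrak d}(z)=\mathcal S_{(\beta_*+\delta)\varrho}(Y)$. With $\mathsf e\triangleq|z|+|\delta|$,*
$$\psi=\partial_\tau z+O(|z|\mathsf e)\quad\text{in every }C^k,\qquad s_{\mathfrak d}(z)=\frac\delta2\mathsf Q(z)-\frac13\mathsf H(z)+O(|z|^2\mathsf e^2).\tag{4.2}$$

*Proof.* ▶ **The linear operator.** By Lemma A.1, $\Delta\partial_\tau:\mathcal X\to\mathcal Y$ is an isomorphism and $\varrho'\partial_\lambda:\mathcal X\to\mathcal Y$ is compact. So $\mathcal L_{\beta_*}$ is Fredholm of index zero.

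By skew-symmetry, its range is orthogonal to $K$. No nonzero element of $K$ is orthogonal to all of $\mathcal Y$, since polynomials are dense in $L^2$. Hence $\dim K$ is at most the codimension of the range, which equals the dimension of the kernel.

Expanding in modes shows that the kernel lies in the closure of $K$. Therefore the kernel is $K$ and the range is $K^\perp\cap\mathcal Y$. Let $\mathsf P$ be the $L^2$-orthogonal projection onto $K$.

▶ **The range equation.** The analytic implicit function theorem gives a unique small $w(z,\mathfrak d)$ with
$$\mathsf Pw=0,\qquad(I-\mathsf P)\,\mathcal G(z+w,\mathfrak d)=0.$$
Set $\chi\triangleq z+w$. By (3.2), $w=O(|z|\mathsf e)$ for model data.

For $\dot z\in K$, define
$$\xi\triangleq\Delta^{-1}\operatorname{curl}\big((dY)^{-1}d_zY[\dot z]\big),\qquad\vartheta_{\mathfrak d}(z)[\dot z]\triangleq-\langle\partial_\tau\xi,\mathcal G\rangle,$$
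where $\Delta^{-1}$ gives the normalized solution. The function $\xi$ depends analytically on $(z,\mathfrak d)$ in $\mathcal B^3$, and $\xi=\dot z$ at $(0,\mathfrak d_{\beta_*})$.

Since $\partial_\tau$ is invertible on $K$, the map $\dot z\mapsto\mathsf P\partial_\tau\xi$ is invertible near that point. Since $\mathcal G\in K$, item (i) follows.

▶ **Analyticity and exactness.** We use the translation argument of [An90]. Let a subscript $\sigma$ denote the shift $\tau\mapsto\tau+\sigma$. By uniqueness,
$$Y_{z,\mathfrak d}(\sigma,\cdot)=Y_{z_\sigma,\mathfrak d_\sigma}(0,\cdot).$$
For the data in (ii), the right side is analytic in $(z,\sigma)$, with values in a Banach space of holomorphic functions near $M$. So $Y$ is analytic in $(z,\tau,x)$. For model data it is also analytic in $\delta$.

By Proposition 2.1(ii), $\vartheta_{\mathfrak d}$ is the differential of $z\mapsto\mathcal S_{\beta\varrho}(Y)$ for model data. For $\mathfrak d_{\kappa,q}$, it is the differential of $z\mapsto c^{-1}\mathcal S_0(F(e^{iq\tau}Y))$, by Lemma 3.2(ii). This proves (ii).

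▶ **Expansion.** For model data, $Y=\mathrm{id}+\nabla^\perp z+O(|z|\mathsf e)$, which gives the formula for $\psi$. Integrate by parts in $\tau$ and use (2.2):
$$\vartheta_{\mathfrak d}(z)[\dot z]=\big\langle\xi\circ Y^{-1},\ \mathcal L_{\beta_*}\psi-\delta\varrho'\partial_\lambda\psi+\{\psi,\Delta\psi\}\big\rangle .$$
The second factor is $O(|z|\mathsf e)$, and $\xi\circ Y^{-1}=\dot z+O(\mathsf e|\dot z|)$. Also $\langle\dot z,\mathcal L_{\beta_*}\psi\rangle=0$. Taking $\dot z=z$, we get
$$\vartheta_{\mathfrak d}(z)[z]=\delta\,\mathsf Q(z)-\mathsf H(z)+O(|z|^2\mathsf e^2).$$
Integration along the segment from $0$ to $z$ gives (4.2). ∎

## 5 Construction of the solutions

### 5.1 Non-degenerate shapes

In this subsection $M=\overline{\mathbb D}$, $\varrho=\varrho_f$ and $\beta_*=\beta_*(f)\triangleq\Lambda_{2,1}/2$. The function $f$ ranges over the open, dense and connected set
$$\mathcal U\triangleq\{f\in\mathcal H_R:\ f_3\neq0\}.$$
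Write $\phi_f(r)e^{2i\lambda}$ for the eigenfunction of $\Lambda_{2,1}$, with $\phi_f>0$ for $0<r<1$ and unit $L^2$ norm. Let
$$K_f\triangleq\operatorname{span}\{\phi_f\cos(2\lambda-\tau),\ \phi_f\sin(2\lambda-\tau)\}.$$

**Proposition 5.1.** *There is an open and dense set $\mathcal O\subset\mathcal U$, containing $\cos3\lambda$, such that for $f\in\mathcal O$ and trivial $\mathbb G$:*

- *$K=K_f$;*
- *the function $s_*\triangleq s_{\mathfrak d_{\beta_*}}$ has a strict local extremum at $0$.*

*Proof.* ▶ **The kernel.** The numbers $1/\Lambda_{m,k}$ are simple eigenvalues of the compact operator $(-\Delta)^{-1}\varrho_f'$ in the angular sector $m$. This operator depends analytically on $f$, and so do the $\Lambda_{m,k}$.

Each unwanted relation (2.3) thus defines the zero set of an analytic function on $\mathcal U$. By Lemma 2.1, this function does not vanish at $\cos3\lambda$. By Baire's theorem, the set $\mathcal O_1\triangleq\{f:K=K_f\}$ is dense. It is open because the dimension of the kernel of a Fredholm operator is upper semicontinuous.

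▶ **Traveling waves of the model.** Let $\mathbb G_0$ be the group of shifts $(\tau,\lambda)\mapsto(\tau+2\sigma,\lambda+\sigma)$. Its invariant modes have $(m,j)=l(2,-1)$ with $l\in\mathbb Z$. For these modes (2.3) reads $\Lambda_{2l,k}=\Lambda_{2,1}$, which forces $|l|=k=1$.

So the kernel in the $\mathbb G_0$-invariant class is $K_f$ for *every* $f\in\mathcal U$. Its dimension is constant, so $\phi_f$ and $\mathsf P$ depend analytically on $f$. We may therefore carry out the reduction in this class with $f$ as an additional analytic parameter. The Taylor coefficients $c_n(f)$ at $\epsilon=0$ of the reduced action
$$\epsilon\mapsto s_*\big(\epsilon\,\phi_f\cos(2\lambda-\tau)\big)$$
are then analytic on all of $\mathcal U$.

For $f\in\mathcal O_1$, every $z\in K$ is $\mathbb G_0$-invariant. By uniqueness, this reduction coincides with the one for trivial $\mathbb G$. Time translations rotate $K_f$ and preserve $s_*$, so $s_*$ depends only on $|z|$. It therefore has a strict local extremum at $0$ as soon as some $c_n(f)$ is nonzero.

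It remains to find $n_0$ with $c_{n_0}(\cos3\lambda)\neq0$. We can then take $\mathcal O\triangleq\mathcal O_1\cap\{c_{n_0}\neq0\}$.

▶ **The case $f=\cos3\lambda$.** We show that $s_*(z)>0$ for small $z\neq0$. Here $\beta_*\varrho=\frac12\mathtt j_2^2h$.

Invariance under $\mathbb G_0$ means $Y(\tau+2\sigma)=R_\sigma Y(\tau)R_{-\sigma}$. Differentiating in $\sigma$ gives
$$h-2\psi=h\circ Y^{-1}.$$
Taking $\sigma=\pi$ shows that $Y(\tau)$ commutes with $R_\pi$. So $Y$ fixes the origin, $\psi$ vanishes there, and $\psi$ contains only even angular frequencies.

Since $Y$ preserves area, $h-2\psi$ has the same integral and the same $L^2$ norm as $h$. That is,
$$\int_M\psi=0,\qquad\int_Mh\psi=\int_M\psi^2.\tag{5.1}$$
Consequently,
$$s_*(z)=\frac12\int_{\mathbb T}\int_M\big(|\nabla\psi|^2-\mathtt j_2^2\psi^2\big).$$

The non-radial part of $\psi$ has angular frequencies $|m|\geqslant2$, so its contribution is nonnegative.

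The radial part $\psi_0$ vanishes on the circle and has zero mean. A minimizer of the Rayleigh quotient among such radial functions solves $-\Delta u=k^2u+\text{const}$. It is thus a multiple of $J_0(kr)-J_0(k)$, and its mean is zero exactly when $J_2(k)=0$. Hence the minimum is $\mathtt j_2^2$, and the nonzero minimizers do not vanish at the origin.

Since $\psi_0(0)=0$, the radial contribution is positive unless $\psi_0=0$. If $\psi_0=0$, then $\int h\psi=0$, and (5.1) gives $\psi=0$. By (4.2), this is impossible for small $z\neq0$. ∎

### 5.2 Proof of Theorem 1.1

Fix $f\in\mathcal O$.

▶ **A stable extremum for the model.** Choose a sign $\varsigma=\pm1$ and a small $r_0>0$ such that $\varsigma s_*>0$ for $0<|z|\leqslant r_0$. Choose a small $\delta\neq0$ with $\varsigma\delta\,\mathsf Q$ negative definite. Set $\beta\triangleq\beta_*+\delta>0$ and $s\triangleq s_{\mathfrak d_\beta}$.

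By continuity, $\varsigma s>0$ on the circle $|z|=r_0$. By (4.2), $\varsigma s$ takes negative values near $0$. Let $-\mu<0$ be its minimum on $|z|\leqslant r_0$. Choose $r_1>0$ such that $\varsigma s>-\mu/2$ for $|z|\leqslant r_1$.

▶ **Persistence.** For small $\kappa$, choose an even integer $q$ with $|q\kappa^2-\beta|\leqslant\kappa^2$, and let $\mathfrak d\triangleq\mathfrak d_{\kappa,q}$. By Lemma 3.2(i), $\mathfrak d\to\mathfrak d_\beta$ as $\kappa\to0$. Hence $\vartheta_{\mathfrak d}\to\vartheta_{\mathfrak d_\beta}$ and $s_{\mathfrak d}\to s$, uniformly on $|z|\leqslant r_0$.

For small $\kappa$, the minimum of $\varsigma s_{\mathfrak d}$ on this disc is therefore attained at a point $z$ with $r_1<|z|<r_0$. This is a critical point, so $\mathcal G=0$ by Proposition 4.1.

By Lemma 3.2(ii) and Proposition 2.1(i), the analytic loop $X=F(e^{iq\tau}Y)$ describes an Euler flow in $\Omega_\kappa$. Rescale time by $t=q\tau$. We obtain an analytic isochronous solution with $T=2\pi q$, whose vorticity satisfies
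$$\zeta\big(q\tau,F(e^{iq\tau}b)\big)=2+\frac{Z(\tau,b)}{qc},\qquad Z\triangleq\Gamma\circ Y^{-1}.\tag{5.2}$$
This proves items 1 and 2.

▶ **The solution is not stationary.** For the model datum and the same $z$, the function $\Gamma\circ Y^{-1}$ equals $\beta\varrho_f+\Delta\psi$. By continuity in $\mathfrak d$ and (4.2),
$$Z=\beta\varrho_f+\Delta\partial_\tau z+O(|z|\mathsf e)+o(1)\qquad(\kappa\to0),$$
uniformly in $\tau$, in $C^2(M)$. The constant in the $O$ term does not depend on $r_0$ or $\delta$.

Since $z(\tau+\pi)=-z(\tau)$, we get
$$Z(0)-Z(\pi)=2\Delta\partial_\tau z(0)+O(|z|\mathsf e)+o(1).$$
If $r_0$ and $\delta$ were chosen small enough, the first term is at least twice as large as the second in the supremum norm. Because $|z|>r_1$, it follows that $Z(0)\neq Z(\pi)$ for small $\kappa$. As $q$ is even, (5.2) gives $\zeta(0)\neq\zeta(\pi q)$.

Since $f_3\neq0$, the domain $\Omega_\kappa$ is not a disc for small $\kappa$, so its isometry group is finite. A rigid solution would stay in a finite set, and by continuity it would be stationary. This proves item 3.

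Finally, $Z(\tau)$ is $C^2$-close to $\beta\varrho_f$. The latter has a single critical point, and it is non-degenerate. Together with (5.2), this proves item 4. ∎

### 5.3 Proof of Theorem 1.2

▶ **The momentum condition.** Choose an integer $\mathtt N\geqslant1$ such that all the numbers $j_i\triangleq\mathtt Nm_i/\Lambda_i$ are integers, and let $\beta_*\triangleq-\mathtt N$. Then $j_3=j_1+j_2$. Also $j_1m_2-j_2m_1\neq0$, because $n_1\neq n_2$.

Let $\mathbb G\subset\mathbb T^2$ be the subgroup that fixes both $e^{i(m_1\lambda+j_1\tau)}$ and $e^{i(m_2\lambda+j_2\tau)}$. A function is $\mathbb G$-invariant exactly when its frequencies $(m,j)$ lie in
$$\mathbb Z(m_1,j_1)+\mathbb Z(m_2,j_2).\tag{5.3}$$
By (2.3), the modes $\mathbf e_{n_i,m_i}e^{ij_i\tau}$ and their conjugates span a subspace of the complexification of $K$. By (4.1), $\mathsf Q$ is positive definite and
$$\mathsf H(z)=\mathtt N\big\langle z,\{\partial_\tau z,\partial_\lambda z\}\big\rangle .$$

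The trilinear form $\int u_1\{u_2,u_3\}$ is totally antisymmetric. So only triples of distinct modes whose frequencies sum to zero contribute to $\mathsf H$. Let $z_i$ be the coefficient of $\mathbf e_{n_i,m_i}e^{ij_i\tau}$ in $z$. Summing over the six orderings, the coefficient of $z_1z_2\bar z_3$ in $\mathsf H$ is
$$-6\pi\mathtt N\,(j_1m_2-j_2m_1)\int_{\mathbb S^2}\mathbf e_{n_1,m_1}\{\mathbf e_{n_2,m_2},\overline{\mathbf e}_{n_3,m_3}\}\neq0 .$$
Thus $\mathsf H$ is a nonzero odd polynomial. Its maximum $\mathsf H_{\max}$ on $\{\mathsf Q=1\}$ is positive.

▶ **A critical point.** By (4.2), the function $\delta^{-3}s_{\mathfrak d_{\beta_*+\delta}}(\delta z)$ is analytic in $(z,\delta)$, for bounded $z$ and small $\delta$. At $\delta=0$ it equals $\frac12\mathsf Q-\frac13\mathsf H$.

Write $z=re$, with $e$ in the compact set
$$\mathcal E\triangleq\{\mathsf Q=1,\ \mathsf H\geqslant\mathsf H_{\max}/2\}.$$
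For $\delta=0$, the function of $r$ has a non-degenerate critical point at $r=1/\mathsf H(e)$, with value $1/(6\mathsf H(e)^2)$. By the implicit function theorem, this point persists for small $\delta$. The critical value is a smooth function of $e$, and it converges uniformly to $1/(6\mathsf H^2)$ as $\delta\to0$.

Its minimum over $\mathcal E$ is therefore attained at an interior point $e_\delta$, and $\mathsf H(e_\delta)\to\mathsf H_{\max}$. Both the radial and the angular derivatives vanish there. So the reduced action has a critical point
$$z_\delta=\frac{\delta}{\mathsf H_{\max}}\,e_\delta+o(\delta).\tag{5.4}$$
By Proposition 4.1, it gives an analytic loop $Y$ for which $\mathcal C_{\beta h}(Y)$ does not depend on $\tau$, where $\beta=-\mathtt N+\delta$.

▶ **The Euler flow.** Take $\delta=\mathtt N\varepsilon/(1+\varepsilon)$, and set
$$\varpi\triangleq-\frac2\beta=\frac{2(1+\varepsilon)}{\mathtt N},\qquad X(t)\triangleq R_t\,Y(\varpi t).$$
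The stream function of $X$ is $(h+\varpi\psi(\varpi t))\circ R_{-t}$. Since $\Delta h=-2h$, its vorticity is
$$\zeta(t)=\varpi\big(\Delta\psi(\varpi t)+\beta h\big)\circ R_{-t}=2x_3+\varpi\,\Delta\psi(\varpi t)\circ R_{-t}.\tag{5.5}$$
Hence $\zeta\circ X=\varpi\,\mathcal C_{\beta h}(Y)$ is constant in time, and $\zeta$ solves (1.1).

The frequencies of $\psi$ lie in (5.3), and $m_i-j_i\varpi=\omega_i$. This gives the form (1.2). The bounds follow from (4.2) and (5.4). If $\varepsilon$ is rational, then so is $\varpi$, and $X$ is periodic.

▶ **The solution is not rigid.** We claim that for small $\delta\neq0$, the functions $\partial_\tau\Delta\psi(0)$ and $\partial_\lambda\Delta\psi(0)$ are linearly independent.

Suppose this fails along a sequence $\delta\to0$. Pass to a subsequence along which $e_\delta\to e$, so that $\mathsf H(e)=\mathsf H_{\max}$. By (4.2) and (5.4), the $\tau$-derivative and the $\lambda$-derivative of $\Delta\partial_\tau e$ are linearly dependent at $\tau=0$.

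In $K$, each harmonic $\mathbf e_{n,m}$ occurs with the single time frequency $j=\mathtt Nm/(n(n+1))$, and $m\neq0$. So all the modes of $e$ have the same ratio $j/m$, and hence the same degree $n$. Then $\{\partial_\tau e,\Delta\partial_\tau e\}=0$, so $\mathsf H(e)=0$. This contradiction proves the claim.

The angular momentum $\int x\,\zeta$ is conserved, and it is nonzero by (5.5). We also have
$$\zeta(2\pi/\varpi)=\zeta(0)\circ R_{-2\pi/\varpi}.$$
The angle $2\pi/\varpi=\pi(\mathtt N-\delta)$ is not a multiple of $2\pi$ when $0<|\delta|<1$. So the angular momentum is vertical.

If $\zeta$ were rigid, the isometries in Definition 1.1 would fix this vector, so they would be rotations $R_\alpha$. Then $\partial_t\zeta(0)$ would be a multiple of $\partial_\lambda\zeta(0)$. By (5.5), this contradicts the claim.

Consider the set of functions
$$2x_3+\varpi\Delta\psi(\tau_0)\circ R_{-\lambda_0},\qquad(\tau_0,\lambda_0)\in\mathbb T^2.$$
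By uniqueness for (1.1), translations of $(\tau_0,\lambda_0)$ define a transitive action of $\mathbb T^2$ on this set. By the claim, the stabilizer is finite, so the set is a two dimensional torus. If $\varepsilon$ is irrational, the line $(\varpi t,t)$ is dense in $\mathbb T^2$, and the orbit of $\zeta$ is dense in this torus.

▶ **The explicit triad.** Take $\mathtt N=70$. The space $K$ is described in Lemma 2.2. The only relations of the form $A+B=C$ among its five frequencies $(m,j)$ are
$$(3,5)+(6,2)=(9,7),\qquad(3,5)+(3,5)=(6,10),\qquad(6,2)+(6,2)=(12,4).$$
The last two involve a repeated mode and do not contribute to $\mathsf H$. Hence $\mathsf H=\operatorname{Re}(\gamma z_1z_2\bar z_3)$ for some $\gamma\neq0$.

The form $\mathsf Q$ is a sum of five diagonal terms. By the inequality of arithmetic and geometric means, at a maximizer of $\mathsf H$ on $\{\mathsf Q=1\}$ the two extra modes vanish and each mode of the triad contributes $1/3$ to $\mathsf Q$. By (4.1), the three waves then have equal kinetic energies. Formula (1.3) follows from (4.2), (5.4) and (5.5). ∎

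## Appendix A. Functional tools

Let $\mathcal P_n$ be the space of restrictions to $M$ of polynomials of degree at most $n$. We use rotation invariant Sobolev norms on $M$. Define $E^k$, $\mathcal A^k$ and $\mathcal B^k$ by the norms
$$\|u\|_{E^k}\triangleq\inf\Big\{\sum_{n\geqslant0}\mathtt r^n\|u_n\|_{H^k}\ :\ u=\sum_nu_n,\ u_n\in\mathcal P_n\Big\},$$
$$\Big\|\sum_ju_je^{ij\tau}\Big\|_{\mathcal A^k}\triangleq\sum_j\|u_j\|_{E^k},\qquad\|u\|_{\mathcal B^k}\triangleq\|u\|_{\mathcal A^k}+\|\partial_\tau u\|_{\mathcal A^k}.$$

**Lemma A.1.** *(i) These are Banach spaces, and they are algebras for $k\geqslant2$. The space $E^2$ embeds continuously in the bounded holomorphic functions on a complex neighborhood of $M$.*

*(ii) On each of the three scales, $\nabla$ loses one unit of $k$ and the normalized inverse $\Delta^{-1}$ gains two. The operator $\mathcal N$ of Lemma 3.1 is bounded from $\mathcal B^2\times\mathcal B^3$ to $\mathcal B^3$.*

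*(iii) The embedding $\mathcal B^3\subset\mathcal A^2$ is compact.*

*(iv) On the disc, for $Y$ near the identity in $\mathcal B^3$, the substitutions $g(\tau,Y),V(\tau,Y)\in\mathcal A^3$ and $D(\tau,Y)\in\mathcal B^3$ are analytic functions of $(Y,\mathfrak d)$.*

*Proof.* (i) The space $E^k$ is a quotient of a weighted $\ell^1$ sum by a closed subspace, so it is complete. The algebra property holds because $H^k(M)$ is an algebra for $k\geqslant2$ and degrees add under multiplication.

By the Bernstein–Walsh inequality [K91], a polynomial of degree $n$ bounded by $1$ on the real unit ball is bounded by $\mathtt r^{n/2}$ on a complex neighborhood that does not depend on $n$. This gives the embedding on the disc. On the sphere, apply the inequality to the harmonic extension.

(ii) An operator that is bounded from $H^k$ to $H^{k'}$ and maps $\mathcal P_n$ into $\mathcal P_{n+2}$ for all $n$ is bounded from $E^k$ to $E^{k'}$. The Sobolev bounds here are the standard elliptic estimates, so only the degrees need to be checked.

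On the sphere, $\Delta$ preserves $\mathcal P_n$. On the disc, the map $u\mapsto\Delta((1-|x|^2)u)$ is injective from $\mathcal P_n$ to itself, hence bijective. So the Dirichlet solution with a source in $\mathcal P_n$ lies in $\mathcal P_{n+2}$. The Neumann solution differs from a Dirichlet solution by a harmonic polynomial of degree at most $n+2$.

(iii) Let $\mathsf P_N$ be the $H^2$-orthogonal projection onto $\mathcal P_N$. By Rellich's theorem and the density of polynomials, $\|I-\mathsf P_N\|_{H^3\to H^2}\to0$. Since $I-\mathsf P_N$ maps each $\mathcal P_n$ into itself, the same convergence holds from $E^3$ to $E^2$. Truncating also to the time frequencies $|j|\leqslant N$ shows that the embedding is a norm limit of finite rank operators.

(iv) We have $\|b^n\|_{\mathcal B^3}\leqslant C(1+n)^3\mathtt r^n$, and the same for $\bar b$. So $b$ and $\bar b$ have spectral radius at most $\mathtt r$. Cauchy's formula on the circle of radius $\mathtt r^{3/2}$ gives $\|Y^n\|_{\mathcal B^3}\leqslant C\mathtt r^{3n/2}$, uniformly for $Y$ in a complex neighborhood of $b$. The same bound holds near $\bar b$. The series defining the substitutions therefore converge uniformly on these neighborhoods, and their sums are analytic. ∎

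## References

[AS] M. Abramowitz, I. Stegun, *Handbook of Mathematical Functions*, 1964.

[AY84] A. Abrashkin, E. Yakubovich, Planar rotational flows of an ideal fluid, *Soviet Phys. Dokl.* 29 (1984).

[An90] S. Angenent, Nonlinear analytic semiflows, *Proc. Roy. Soc. Edinburgh A* 115 (1990).

[A66] V. Arnold, Sur la géométrie différentielle des groupes de Lie de dimension infinie et ses applications à l'hydrodynamique des fluides parfaits, *Ann. Inst. Fourier* 16 (1966).

[BHM23] M. Berti, Z. Hassainia, N. Masmoudi, Time quasi-periodic vortex patches of Euler equation in the plane, *Invent. Math.* 233 (2023).

[BFMT25] R. Bianchini, L. Franzoi, R. Montalto, S. Terracina, Large amplitude quasi-periodic traveling waves in two dimensional forced rotating fluids, *Comm. Math. Phys.* (2025).

[B82] J. Burbea, Motions of vortex patches, *Lett. Math. Phys.* 6 (1982).

[CCG19] A. Castro, D. Córdoba, J. Gómez-Serrano, Uniformly rotating smooth solutions for the incompressible 2D Euler equations, *Arch. Ration. Mech. Anal.* 231 (2019).

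[CG22] A. Constantin, P. Germain, Stratospheric planetary flows from the perspective of the Euler equation on a rotating sphere, *Arch. Ration. Mech. Anal.* 245 (2022).

[CF13] N. Crouseilles, E. Faou, Quasi-periodic solutions of the 2D Euler equation, *Asymptot. Anal.* 81 (2013).

[DE23] T. Drivas, T. Elgindi, Singularity formation in the incompressible Euler equation in finite and infinite time, *EMS Surv. Math. Sci.* 10 (2023).

[DEJ24] T. Drivas, T. Elgindi, I.-J. Jeong, Twisting in Hamiltonian flows and perfect fluids, *Invent. Math.* 238 (2024).

[DMSY22] T. Drivas, G. Misiołek, B. Shi, T. Yoneda, Conjugate and cut points in ideal fluid motion, *Ann. Math. Québec* 46 (2022).

[EMP06] D. Ebin, G. Misiołek, S. Preston, Singularities of the exponential map on the volume-preserving diffeomorphism group, *Geom. Funct. Anal.* 16 (2006).

[EFR25] A. Enciso, A. J. Fernández, D. Ruiz, Uniformly rotating Euler flows with compactly supported velocity, preprint (2025).

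[EPT23] A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher, *J. Differential Equations* 354 (2023).

[FHM26] L. Franzoi, T. Hmidi, R. Montalto, Time-periodic vortices near translating symmetric dipole patches, arXiv:2607.07613.

[FR26] L. Franzoi, E. Roulley, Quasi-periodic traveling electron layers, arXiv:2605.25885.

[HHM25] Z. Hassainia, T. Hmidi, N. Masmoudi, Rigorous derivation of the leapfrogging motion for planar Euler equations, *Invent. Math.* (2025).

[HHR24] Z. Hassainia, T. Hmidi, E. Roulley, Desingularization of time-periodic vortex motion in bounded domains via KAM tools, preprint (2024).

[H40] B. Haurwitz, The motion of atmospheric disturbances on the spherical earth, *J. Marine Res.* 3 (1940).

[KL07] E. Kartashova, V. L'vov, Model of intraseasonal oscillations in Earth's atmosphere, *Phys. Rev. Lett.* 98 (2007).

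[K91] M. Klimek, *Pluripotential Theory*, Oxford University Press, 1991.

[M93] G. Misiołek, Stability of flows of ideal fluids and the geometry of the group of diffeomorphisms, *Indiana Univ. Math. J.* 42 (1993).

[M15] G. Misiołek, The exponential map near conjugate points in 2D hydrodynamics, *Arnold Math. J.* 1 (2015).

[Mo76] J. Moser, Periodic orbits near an equilibrium and a theorem by Alan Weinstein, *Comm. Pure Appl. Math.* 29 (1976).

[W73] A. Weinstein, Normal modes for nonlinear Hamiltonian systems, *Invent. Math.* 20 (1973).

[ZF14] V. Zheligovsky, U. Frisch, Time-analyticity of Lagrangian particle trajectories in ideal fluid flow, *J. Fluid Mech.* 749 (2014).
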